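\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\T{\mathbb T}\def\Z{\mathbb Z}\def\E{\mathbb E}\def\FF{\mathbb F}\def\A{\mathbb A}
\def\F{\mathcal F}\def\cR{\mathcal R}\def\K{\mathfrak K}
\def\x{{\bf x}}\def\y{{\bf y}}\def\la{\lessapprox}

\begin{document}

\title[Discrete restriction beyond decoupling]{Discrete Fourier restriction to the sphere beyond the decoupling exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We enlarge the known range for the discrete Fourier restriction to the sphere in every dimension $n\ge4$, on both sides of the critical index. In high dimensions we settle all but a proportion $O(n^{-1/2})$ of the range left open by decoupling. The new ingredients are an equidistribution property of extremal level sets and moment estimates for Kloosterman sums with composite modulus.
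\end{abstract}
\maketitle

\section{Introduction}

Given positive integers $n$ and $\lambda$, put $N=[\lambda^{1/2}]+1$ and
$$\F_{n,\lambda}=\{\xi\in\Z^n:|\xi|^2=\lambda\}.$$
Write $e(z)=e^{2\pi iz}$. By an eigenfunction we mean a sum $F(x)=\sum_{\xi\in\F_{n,\lambda}}a_\xi e(\xi\cdot x)$ on $\T^n=\mathbb R^n/\Z^n$. The following problem goes back to Bourgain \cite{Bo}.

\begin{conjecture}\label{conj}
If $n\ge3$, $p\ge\frac{2n}{n-2}$ and $\epsilon>0$, then every eigenfunction satisfies
\begin{equation}\label{super}
\|F\|_p\lesssim_\epsilon N^{\frac{n-2}2-\frac np+\epsilon}\|F\|_2.
\end{equation}
\end{conjecture}

An equivalent form is that
\begin{equation}\label{sub}
\|F\|_p\lesssim_\epsilon N^\epsilon\|F\|_2
\end{equation}
for $p\le\frac{2n}{n-2}$. We move towards the critical index from both sides.

\begin{theorem}\label{main}
There is an absolute constant $C>0$ with the following property. Let $n\ge4$ and
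$$a=\max\{10^{-5}n^{-3},\;1-Cn^{-1/2}\},\qquad b=\frac a{3-2a}.$$

(i) Inequality \eqref{sub} holds for $2\le p\le2+\dfrac4{n-1-a}$.

(ii) Inequality \eqref{super} holds for $p\ge2+\dfrac4{n-3+b}$.
\end{theorem}

The conjecture is the same statement with $a=b=1$, and it remains open. Bourgain and Demeter \cite{BD2}, improving on \cite{BD1}, obtained \eqref{super} for $p>\frac{44}7$ when $n=4$ and for $p>\frac{14}3$ when $n=5$. Their decoupling theorem \cite{BD3} then gave the case $a=b=0$, that is, \eqref{sub} for $p\le\frac{2(n+1)}{n-1}$ and \eqref{super} for $p\ge\frac{2(n-1)}{n-3}$. To our knowledge neither range has been enlarged since, for any $n\ge 4$. Pezzi \cite{Pe} removed the factor $N^\epsilon$ for $n\ge5$ and $p>\frac{2n}{n-4}$. For $n=4$, Mudgal \cite{Mu} lowered the exponent $7/3$ in the additive energy estimate of \cite{BD2}.

In low dimensions our gain is very small: we reach $p\ge6-2\cdot10^{-7}$ for $n=4$ and $p\ge4-2\cdot10^{-8}$ for $n=5$. Its interest is that the exponent $\frac{2(n+1)}{n-1}$ is sharp for the paraboloid, so no argument that treats the two surfaces alike can give (i). For instance, (i) shows that each $\Lambda\subset\F_{5,\lambda}$ has additive energy $O_\epsilon(N^\epsilon|\Lambda|^{5/2-10^{-8}})$, below the exponent $5/2$ of \cite{BD2}. In high dimensions both $a$ and $b$ are $1-O(n^{-1/2})$.

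To prove (i) we relax the equation $|\xi|^2=\lambda$ to a congruence. This leads to a bilinear form in Kloosterman sums over a level set of $F$, and Weil's bound alone only recovers the decoupling exponent. We first use decoupling to show that an extremal level set is well distributed among the cosets of $d^{-1}\Z^n$, for most $d$. We then take a composite modulus and find cancellation by the moment method of Karatsuba \cite{Kar}. Factoring the modulus is in the spirit of Graham and Ringrose \cite{GR}.

Section \ref{s2} contains the equidistribution statement. Sections \ref{s3} and \ref{s4} treat all $n\ge4$, using an idea of Xu \cite{Xu} that was developed further in \cite{FKMS}. Section \ref{s5} gives an elementary incidence argument for large $n$. A level set estimate from the circle method is proved in Section \ref{s6}, and the pieces are assembled in Section \ref{s7}. We end with some comments on what remains.

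\section{Some background on congruences and level sets}\label{s2}

From now on $n\ge4$, $N$ is large, and implicit constants may depend on $n$. We write $X\la Y$ if $X\lesssim_\epsilon N^\epsilon Y$ for all $\epsilon>0$. The symbol $\E$ denotes an average. Put
$$\beta=\frac2{n+1},\qquad\Delta_\xi=|\xi|^2-\lambda,$$
and let $P$ be the orthogonal projection onto the eigenfunctions. The dual of \eqref{sub} at $p=\frac{2(n+1)}{n-1}$, proved in \cite{BD3}, gives
\begin{equation}\label{dec}
\|Pg\|_2\la\|g\|_1^\beta\|g\|_2^{1-\beta}\le|\operatorname{supp}g|^{\beta/2}\|g\|_2.
\end{equation}

\subsection{Congruences}
A \emph{$d$-coset} is a coset of $d^{-1}\Z^n/\Z^n$ in $\T^n$. Let $A_d$ be the averaging operator over $d$-cosets. Let $\Pi_d$ and $\cR_d$ be the Fourier multipliers with symbols $1_{d|\Delta_\xi}$ and $c_d(\Delta_\xi)$, where $c_d$ is the Ramanujan sum. Both act on each $d$-coset separately, so they commute with multiplication by $1_B$ when $B$ is a union of $d$-cosets. Also $P\Pi_d=P$.

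Until Section \ref{s6}, each modulus is a product of $O(1)$ distinct primes not dividing $2\lambda$. Thus
\begin{equation}\label{mob}
d\,\Pi_d=\sum_{d'|d}\cR_{d'},\qquad\cR_d=\sum_{d'|d}\pm d'\,\Pi_{d'},\qquad\cR_d=\prod_{\ell|d}\cR_\ell,
\end{equation}
where $\ell$ runs over primes and the sign is $+$ for $d'=d$. With $\chi$ the Legendre symbol, define
$$\kappa_\ell(z)=\ell^{-1/2}\sum_{t\in\FF_\ell^*}\chi(t)^n\,e\Big(\frac{t+\lambda|z|^2(4t)^{-1}}\ell\Big),\qquad z\in\FF_\ell^n.$$
This is a Kloosterman or Sali\'e sum. We have $|\kappa_\ell|\le2$ and $\overline{\kappa_\ell}=\chi(-1)^n\kappa_\ell$.

Identify a $d$-coset with $\prod_{\ell|d}\FF_\ell^n$ by writing its points as $x_0+\sum z_\ell/\ell$, and put $\kappa_d=\prod_{\ell|d}\kappa_\ell$. Two points are congruent mod $\ell$, meaning that they have the same coordinate $z_\ell$, exactly when they lie in one $(d/\ell)$-coset. Evaluating Gauss sums, we find that on each $d$-coset
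\begin{equation}\label{ker}
\cR_dg(x)=\varepsilon_d\,d^{-\frac{n-1}2}\sum_y\kappa_d(x-y)g(y),\qquad|\varepsilon_d|=1.
\end{equation}
In particular $|\cR_dg|\lesssim d^{\frac{n+1}2}A_d|g|$.

For even $k$ and $\y=(y_1,\dots,y_k)$ let
$$\Phi_\ell(\y)=\E_{x\in\FF_\ell^n}\prod_{j=1}^k\kappa_\ell(x-y_j).$$
If $Y$ is a subset of a $d$-coset and $|g|\le1$, then expanding the power and averaging $x$ over the coset gives
\begin{equation}\label{kar}
\E_x\big|\E_{y\in Y}\,g(y)\kappa_d(x-y)\big|^k\le\E_{\y\in Y^k}\prod_{\ell|d}|\Phi_\ell(\y)|.
\end{equation}

Call a family of moduli $d\sim D\le N^{O(1)}$ \emph{dense} if it has $\gtrapprox D$ members. A \emph{step function} is bounded by $N^{O(1)}$ and constant on the cubes of a grid $M^{-1}\Z^n$ with $M\le N^{O(1)}$.

\begin{lemma}\label{div}
Let $d$ range over a dense family, and let $g,g_d$ be step functions. Up to errors $O(N^{-A})$ with $A$ arbitrary,
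$$\E_d\|\Pi_dg\|_2^2\la\|Pg\|_2^2+\frac{\|g\|_2^2}D,\qquad
\|(I-P)\E_d\Pi_dg_d\|_2^2\la\frac1D\,\E_d\|\Pi_dg_d\|_2^2.$$
\end{lemma}
\begin{proof}
A step function satisfies $\|g(\cdot+z)-g\|_2^2\le N^{O(1)}|z|$. So the frequencies $|\xi|>N^{A'}$ contribute $O(N^{-A})$ if $A'$ is large. For the other $\xi\notin\F_{n,\lambda}$, the divisor bound gives $\E_d1_{d|\Delta_\xi}\la1/D$. Now use Plancherel, together with Cauchy--Schwarz in $d$ for the second inequality.
\end{proof}

The lemma will only be applied to step functions, and the errors will be ignored.

\subsection{An extremal level set}\label{ext}
Fix $0<a<1$ and $p=2+\frac4{n-1-a}$. Let $\Gamma$ be the supremum of $\alpha|\{|F|>\alpha\}|^{1/p}$ over all $\alpha>0$ and all eigenfunctions with $\|F\|_2=1$. As $\|F\|_\infty\le N^{O(1)}$, inequality \eqref{sub} follows from $\Gamma\la1$. We may assume $\Gamma\ge2$. Fix $F$ and $\alpha\ge1$ attaining at least $\Gamma/2$.

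Let $E$ be the union of the grid cubes of side $N^{-2n}$ that meet $\{|F|>\alpha\}$. Since $F$ varies by less than $1/2$ on each cube, there is a step function $f$ with $|f|=1_E$ and $\operatorname{Re}F\bar f\ge\alpha/2$ on $E$. Put
$$\mu=\alpha^2|E|.$$
Our task is to prove
\begin{equation}\label{goal}
\mu\la|E|^{\frac2{n+1-a}}.
\end{equation}
We have
\begin{align}
\alpha|E'|&\le2\|P(f1_{E'})\|_2&&\text{for }E'\subset E,\label{low}\\
\|Pg\|_2^2&\lesssim\mu|E|&&\text{for }|g|\le1_E.\label{up}
\end{align}
The first bound comes from pairing with $F$. The second holds because every normalized eigenfunction $F'$ satisfies $\int_E|F'|\lesssim\Gamma|E|^{1-1/p}\lesssim\alpha|E|$. Note also that $\mu\le4$, and that $\mu\la|E|^\beta$ by \eqref{dec} and \eqref{low}.

Let $|g|\le1_E$, let $d$ range over a dense family, and let $B_d$ be a union of $d$-cosets. Since $\|\Pi_d(1_{B_d}g)\|_2\le\|\Pi_dg\|_2$, Lemma \ref{div} and \eqref{up} give
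\begin{equation}\label{amp}
\E_d\|\Pi_dg\|_2^2\la(\mu+D^{-1})|E|,\qquad\|\E_d\Pi_d(1_{B_d}g)\|_2^2\la(\mu+D^{-2})|E|.
\end{equation}

The next result says that crowded cosets carry little of $E$.

\begin{proposition}\label{spread}
Let $d\sim D$ range over a dense family and write $\theta=\E_d|E\cap B_d|/|E|$.

(a) If $D^2\mu\la1$ and $B_d$ is the union of the $d$-cosets containing more than $\nu$ points of $E$, then $\theta^2\mu\la(|E|/\nu)^\beta$.

(b) If $D^2\mu\ge1$ and $B_d=\{A_d1_E>\Theta|E|\}$, then $\theta^2\la\Theta^{-\beta}(1+\frac1{D\mu})^\beta$.
\end{proposition}
\begin{proof}
Suppose $|B_d|\le v$ for all $d$, and let $h=\E_d1_{B_d}\Pi_df$. Then $\operatorname{Re}\langle F,h\rangle\ge\frac12\theta\alpha|E|$. By Cauchy--Schwarz and \eqref{amp},
$$\|h\|_1^2\la v(\mu+D^{-1})|E|,\qquad\|h\|_2^2\la(\mu+D^{-2})|E|.$$
Applying \eqref{dec} to $h$ gives
$$\theta^2\mu\la v^\beta(\mu+D^{-1})^\beta(\mu+D^{-2})^{1-\beta}.$$
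In (a) take $v\sim D^n|E|/\nu$. The powers of $D$ cancel because $(n-1)\beta=2(1-\beta)$. In (b) take $v=1/\Theta$.
\end{proof}

\section{Moments of Kloosterman sums}\label{s3}

In this section and the next, $k=2000n^3$ and $J=30n$. We fix a prime $\ell\nmid2\lambda$ and drop it from $\kappa_\ell$ and $\Phi_\ell$. Here is the estimate that we need.

\begin{proposition}\label{FF}
Let $\rho$ be a probability measure on $\FF_\ell^n$ that gives each point mass at most $3\ell^{-3/2}$. Then
$$\int|\Phi|^J\,d\rho^k\lesssim\ell^{-3J/2},$$
uniformly in $\ell$, $\lambda$ and $\rho$.
\end{proposition}

We may assume that $\ell$ is large. The definitions of $\kappa$ and $\Phi$ extend in the usual way to each finite extension $\FF$ of $\FF_\ell$, and we write $u=|\FF|$.

We recall some standard facts, see \cite{Ka}. Up to sign, $\kappa(z)$ is the trace function at $v=\lambda|z|^2/4$ of a sheaf $\mathcal K$ on $\A^1$ with integer weights $\le0$. On $v\ne0$ it is lisse and pure of rank two. For even $n$, its geometric monodromy group is $SL_2$ and its local monodromy at $0$ is a nontrivial unipotent. For odd $n$, Sali\'e's evaluation shows that the group is dihedral of order $2\ell$ and that the local monodromy at $0$ is a reflection. In both cases wild inertia at $\infty$ acts through the Artin--Schreier characters of $\pm2\sqrt v$.

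We start with a weak bound, of the type studied in \cite{FKM}, and then amplify it.

\begin{lemma}\label{weak}
Let $W\subset\A^n$ be a closed, geometrically irreducible variety over $\FF_\ell$, of dimension $w\ge2$ and degree less than $\ell/2$. Fix $m\ge1$. For all but a proportion $O(u^{-4m/3})$ of the tuples $\x\in(\FF^n)^m$,
\begin{equation}\label{wk}
\sum_{y\in W(\FF)}\prod_{i=1}^m\kappa(x_i-y)=O(u^{w-1/2}).
\end{equation}
The constants may depend on $\ell,\lambda,W,m$, but not on $\FF$ or $\x$.
\end{lemma}
\begin{proof}
Let $W^\circ$ be the smooth locus, and regard $Q_x(y)=|x-y|^2$ as a function on $W$. If $Q_x\ne0$, the \emph{components of $x$} are the geometric components of its zero set in $W^\circ$. There are $O(1)$ of them, each of dimension $w-1\ge1$.

\smallskip
\emph{Step 1.} We count four kinds of points $x\in\FF^n$.

(A) \emph{$Q_x$ vanishes on a given variety of positive dimension for $O(u^{n-2})$ points $x$.} Indeed, vanishing at two distinct points puts $x$ on a hyperplane section of an irreducible quadric.

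(B) \emph{$Q_x$ equals a given nonzero function for $O(u^{n-3})$ points $x$.} Let $y_0+V$ be the affine span of $W$. If $Q_{x'}=Q_x$, then $x'\in x+V^\perp$ and $|x'-y_0|^2=|x-y_0|^2$. This gives codimension at least $3$, unless $\dim V=2$ and the last equation holds on all of $x+V^\perp$. In that case $V^\perp$ is totally isotropic and $x-y_0\in V$. As $n\ge4$, this forces $V=V^\perp$, and so $Q_x=0$.

(C) \emph{The nonzero $Q_x$ with a given set of components fall into $O(1)$ classes up to scalars, and so come from $O(u^{n-2})$ points $x$.} On the normalization of the projective closure of $W$, the divisor of $Q_x$ has bounded multiplicities and is supported on these components and on the complement of $W^\circ$. This leaves $O(1)$ divisors. Now use (B).

(D) \emph{If $n$ is odd, $Q_x$ vanishes to order at least two along one of its components for $O(u^{n-2})$ points $x$.} Consider the variety of pairs $(x,y)$ with $y\in W^\circ$, $Q_x(y)=0$ and $x-y\perp T_yW$. Projecting to $y$ shows that its dimension is at most $n$. If $w=2$ the dimension is at most $n-1$, because $n\ge5$ and so $(T_yW)^\perp$ is not totally isotropic. The fiber above each $x$ in question has dimension at least $w-1$. So these $x$ lie in a variety of dimension at most $n-2$.

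Call $x$ \emph{exceptional} if $Q_x=0$, if $x$ has no components, or if $x$ is as in (D). There are $O(u^{n-2})$ exceptional points.

\smallskip
\emph{Step 2.} Fix $\x$. Let $U\subset W^\circ$ be the complement of all components of all $x_i$, and let $\pi$ be its geometric fundamental group. Pulling back $\mathcal K$ by $\lambda Q_{x_i}/4$ gives a semisimple representation $V_i$ of $\pi$. By Deligne's theorem \cite{De}, \eqref{wk} holds if $\bigotimes V_i$ has no invariants. The constant is uniform because Betti numbers are bounded in algebraic families.

Let $x_i$ be non-exceptional, let $Z$ be one of its components, and let $H$ be the closed normal subgroup of $\pi$ generated by inertia at $Z$. It acts trivially on $V_j$ if $Z$ is not a component of $x_j$. We claim that it acts irreducibly on $V_i$.

For even $n$, the monodromy group of $V_i$ has finite index in $SL_2$, so it equals $SL_2$. It is normally generated by any nontrivial unipotent. For odd $n$, inertia at $Z$ gives a reflection. On a general curve section of $W$, the function $Q_{x_i}$ has a pole of order less than $\ell$, and this gives an element of order $\ell$. So the monodromy group is the whole dihedral group, which is normally generated by any reflection. The claim follows.

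Consequently \eqref{wk} holds if a non-exceptional $x_i$ has a component shared with no other index.

Suppose next that $x_i$ and $x_j$ are non-exceptional and have the same components, none of them shared with a third index. If \eqref{wk} fails, then $V_i\otimes V_j$ has a line of $H$-invariants. This line is stable under $\pi$, so
\begin{equation}\label{end}
\operatorname{End}V_i\cong\operatorname{End}V_j.
\end{equation}
Given $x_i$, two proportional functions $g$ and $cg$ with $c\ne1$ cannot both occur as $Q_{x_j}$ in \eqref{end}. Indeed, at a pole of $g$ on a general curve section, the nontrivial wild characters would be those of $\pm2\sqrt{\lambda g}$ and of $\pm2\sqrt{c\lambda g}$. These differ because the order of the pole is less than $\ell$. By (C) and (B), only $O(u^{n-3})$ points $x_j$ are possible.

\smallskip
\emph{Step 3.} Let $\x$ violate \eqref{wk}. Join two indices if their points share a component, and consider a connected part of this graph with $s$ vertices. We choose its points along a spanning tree. By (A), each point after the first is confined to a proportion $O(u^{-2})$ of $\FF^n$.

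If the part contains an exceptional point, start from that point, to get a proportion $O(u^{-2s})$. If $s\ge3$, we get $O(u^{-2(s-1)})$. Otherwise Step 2 shows that $s=2$ and that the proportion is $O(u^{-3})$. Each of these is $O(u^{-4s/3})$. Multiply over the parts and sum over the $O(1)$ graphs.
\end{proof}

The degree of a closed set will mean the sum of the degrees of its components.

\begin{lemma}\label{strat}
Let $W$ be as in Lemma \ref{weak}, with degree at most $D$. There is a closed set $Z\subset W^k$ of degree $O_D(1)$ and codimension at least $k/8$, such that $|\Phi|\lesssim_D\ell^{-3/2}$ on $W(\FF_\ell)^k\setminus Z$. The constants do not depend on $\ell$ or $\lambda$.
\end{lemma}
\begin{proof}
We follow Xu's method. The restriction of $\Phi$ to $W^k$ is the trace function of a complex with integer weights \cite{De}. Its complexity is $O_D(1)$ by \cite[Theorem 6.8]{QST}. By \cite[Theorem 6.23]{QST} and induction on the dimension, $W(\FF_\ell)^k$ is covered by $O_D(1)$ smooth, geometrically irreducible, locally closed $\FF_\ell$-varieties $Z'\subset W^k$ of degree $O_D(1)$, on which the cohomology sheaves are lisse of rank $O_D(1)$.

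On each $Z'$ consider the alternating sum of these sheaves. Either all its weights are at most $-3$, and then $|\Phi|\lesssim_D\ell^{-3/2}$ on $Z'(\FF_\ell)$, or some weight is at least $-2$. In the second case, for each even $m\ge2$,
\begin{equation}\label{xu}
\limsup_{u\to\infty}\;u^{m-\dim Z'}\sum_{\y\in Z'(\FF)}|\Phi(\y)|^m>0.
\end{equation}
This is Xu's dichotomy for virtual lisse trace functions, see \cite[Proposition 1.3 and Section 3]{Xu}.

Take $m=3k/8$. Since $k$ and $m$ are even, $\Phi$ is real, and Lemma \ref{weak} gives
$$\sum_{\y\in W(\FF)^k}|\Phi(\y)|^m=\E_\x\Big(\sum_{y\in W(\FF)}\prod_{i=1}^m\kappa(x_i-y)\Big)^k=O(u^{kw-k/2}).$$
So \eqref{xu} forces $\dim Z'\le kw-k/8$. Let $Z$ be the union of the closures of these $Z'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{FF}]
For a positive measure $\sigma$ on $\FF_\ell^n$ put
$$\|\sigma\|_*^k=\int|\Phi|^Jd\sigma^k=\E_{x_1,\dots,x_J}\Big(\int\prod_{i=1}^J\kappa(x_i-y)\,d\sigma(y)\Big)^k.$$
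The second expression shows that $\|\cdot\|_*$ is subadditive and is at most $2^J$ times the total mass.

Choose constants $1=D_n<D_{n-1}<\dots<D_0$, each large in terms of the previous one. In this proof a variety is closed, geometrically irreducible and defined over $\FF_\ell$. Let $W$ be a variety of dimension $w\ge2$ and degree at most $D_w$. A measure on $W$ is \emph{spread} if each proper subvariety of degree at most $D_{w-1}$ carries less than a proportion $\ell^{-1/(5n)}$ of it. The $\FF_\ell$-points of a closed set of bounded degree are covered by boundedly many varieties of bounded degree contained in it. So each proper closed subset of $W$ of degree $O_{D_w}(1)$ carries a proportion $O(\ell^{-1/(5n)})$ of a spread measure.

Let $\sigma$ be a spread probability measure on $W$, and let $Z$ be given by Lemma \ref{strat}. Choose $y_1,\dots,y_k$ in turn according to $\sigma$, and let $Z_j$ be the fiber of $Z$ above $(y_1,\dots,y_j)$. Call step $j$ special if $Z_j\neq\emptyset$ and $\dim Z_j>\dim Z_{j-1}-w$. Given the earlier choices, this confines $y_j$ to a proper closed subset of $W$ of degree $O_{D_w}(1)$. If $\y\in Z$, at least $k/(8w)$ steps are special. Hence $\sigma^k(Z)\lesssim\ell^{-k/(40n^2)}=\ell^{-50n}$, and so
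$$\|\sigma\|_*^k\lesssim\ell^{-3J/2}.$$

It remains to split $\rho$ into spread measures and a remainder of mass less than $\ell^{-1/5}$. Suppose the part of $\rho$ not yet used has mass at least $\ell^{-1/5}$. Start from $W=\A^n$, and pass to a subvariety whenever the spreading condition fails. After at most $n$ steps the mass is still at least $\ell^{-2/5}$. A curve of bounded degree has mass $O(\ell^{-1/2})$, so we stop in dimension at least two, with a spread measure. Remove it and repeat. By subadditivity, $\|\rho\|_*\lesssim\ell^{-3J/(2k)}+\ell^{-1/5}$, which suffices.
\end{proof}

\begin{remark}
This is where the sphere is distinguished from the paraboloid. For the paraboloid, $\kappa$ is replaced by a pure phase in $|z'|^2/z_n$. The analogue of Proposition \ref{FF} then fails for the uniform measure on the hyperplane $y_n=0$.
\end{remark}

\section{The algebraic approach}\label{s4}

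\begin{theorem}\label{all}
For each $n\ge4$, \eqref{sub} holds with $p=2+\frac4{n-1-a}$ and $a=10^{-5}n^{-3}$.
\end{theorem}
\begin{proof}
We use the notation of Section \ref{ext}. Put
$$T=|E|^{-\beta},\qquad L=T^{\frac1{40n}},\qquad\tau=10^{-5}n^{-4}.$$
We know that $\mu\la T^{-1}$, and \eqref{goal} will follow from $\mu\la T^{-1-\tau}$. So fix $\eta>0$ and assume for contradiction that
\begin{equation}\label{hyp}
\mu\ge N^\eta T^{-1-\tau}.
\end{equation}
In particular $T\ge N^{\eta/2}$.

\smallskip
\emph{Step 1: choice of a modulus.} Let $q_0$ be a product of $28n+1$ distinct random primes in $[L,2L]$. Each divisor $d$ with $20n$ prime factors ranges over a dense family with $D=T^{1/2}$. Proposition \ref{spread}(a) with $\nu=L$ gives $\theta^2\la N^{-\eta}T^\tau L^{-\beta}\le N^{-\eta}$. So we can fix $q_0$ and keep at least half of $E$, in such a way that for each such $d$, every $d$-coset contains at most $L$ of the points kept.

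Let $\omega_i=L^{1+3i/2}$. For $i=1,\dots,8n+1$ in turn, and for each $q|q_0$ with $20n+i$ prime factors, remove from the current set all $q$-cosets containing more than $\omega_i$ of its points. What is left at the end has measure at most
$$\omega_{8n+1}\,q_0^{-n}\le L^{-8n^2+31n+5/2}|E|\le L^{-3/2}|E|.$$
So one of the $O(1)$ removed sets, say $E_*$ with modulus $q$ and index $i$, has $|E_*|\gtrsim|E|$.

Let $Y$ be a nonempty intersection of $E_*$ with a $q$-coset. Then $|Y|>\omega_i$, while for $\ell|q$ each $(q/\ell)$-coset contains at most $\omega_{i-1}$ points of $Y$. Therefore:
\begin{enumerate}
\item for $\ell|q$, each class mod $\ell$ contains at most $L^{-3/2}|Y|$ points of $Y$;
\item $|Y|\lesssim L^n\omega_{i-1}\le L^{i-9n-1/2}q^{1/2}\le T^{-1/50}q^{1/2}$;
\item for $d|q$, each $d$-coset contains $O(d)$ points of $E_*$.
\end{enumerate}
For (3), use the bound $L$ if $d>1$ has at most $20n$ prime factors, and use (2) if it has more.

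Let $g=f1_{E_*}$. From (3), \eqref{mob} and \eqref{ker} we get
\begin{equation}\label{pid}
\|\Pi_dg\|_2^2\lesssim|E|/d\qquad\text{for }d|q.
\end{equation}

\smallskip
\emph{Step 2: reduction to a bilinear form.} Put $R=T^{1+\tau}/q$, so that $T^{1/4}\le R\le T^{1/2}$. Let $r$ range over the primes in $[R,2R]$. Apply Lemma \ref{div} to $\Pi_dg$, and use \eqref{up} and \eqref{pid}. This gives
\begin{equation}\label{pidr}
\E_r\|\Pi_{dr}g\|_2^2\la\Big(\mu+\frac1{dR}\Big)|E|\qquad\text{for }d|q.
\end{equation}

Let $G_r=\{A_{qr}1_{E_*}\le T^\tau|E|\}$. Its complement is a union of $qr$-cosets of measure at most $T^{-\tau}$. By \eqref{low}, \eqref{dec} and \eqref{pidr},
$$\alpha^2\,\E_r|E_*\setminus G_r|^2\lesssim\E_r\|P(1_{G_r^c}\Pi_{qr}g)\|_2^2\la T^{-\beta\tau}\alpha^2|E|^2.$$
Thus $G_r$ contains most of $E_*$ on average, and \eqref{low} gives
$$\mu|E|\lesssim\E_r\|\Pi_{qr}(1_{G_r}g)\|_2^2=\E_r\langle\Pi_{qr}(1_{G_r}g),g\rangle.$$
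By \eqref{mob}, $\Pi_{qr}$ equals $(qr)^{-1}\cR_{qr}$ plus terms $\pm\frac d{qr}\Pi_d$ with $d$ a proper divisor of $qr$. For these terms we use $|\langle\Pi_d(1_{G_r}g),g\rangle|\le\|\Pi_dg\|_2^2$, together with \eqref{pid} and \eqref{pidr}. We obtain
\begin{equation}\label{red}
\mu|E|\la\Big(\frac\mu L+T^{-1-\tau}\Big)|E|+|\langle h,q^{-1}\cR_qg\rangle|,\qquad h=\E_r\,r^{-1}\cR_r(1_{G_r}g).
\end{equation}

We need two bounds for $h$. Since $r^{-1}\cR_r=\Pi_r-r^{-1}I$ and $\mu\la R^{-2}$, \eqref{amp} gives
\begin{equation}\label{h2}
\|h\|_2^2\la R^{-2}|E|.
\end{equation}
By \eqref{ker} and the definition of $G_r$,
\begin{equation}\label{h1}
\int|h|\,A_q1_{E_*}\lesssim R^{\frac{n-1}2}\,\E_r\int_{E_*\cap G_r}A_{qr}1_{E_*}\le R^{\frac{n-1}2}T^\tau|E|^2.
\end{equation}

\smallskip
\emph{Step 3: cancellation.} On a $q$-coset that meets $E_*$ in $Y$, \eqref{ker} reads
$$|q^{-1}\cR_qg|=q^{\frac{n-1}2}(A_q1_{E_*})\,S,\qquad S(x)=|\E_{y\in Y}g(y)\kappa_q(x-y)|.$$
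By (1), Proposition \ref{FF} applies to the distribution of $Y$ mod $\ell$ for each $\ell|q$. There are at most $J$ such primes. So \eqref{kar} and H\"older's inequality give
$$A_qS^k\lesssim q^{-3/2}.$$

Let $s=T^{-n\tau}$, and note that $s^{-k}=T^{1/50}$. By \eqref{h1}, the set $\{S\le s\}$ contributes to the inner product in \eqref{red} at most a constant times
$$s\,(qR)^{\frac{n-1}2}T^\tau|E|^2=T^{-1-\frac{n-1}2\tau}|E|\le T^{-1-\tau}|E|.$$
On the complement we use (2):
$$\int_{S>s}|q^{-1}\cR_qg|^2\lesssim s^{-k}q^{n-1}q^{-3/2}\int(A_q1_{E_*})^2\lesssim q^{-2}|E|.$$
By \eqref{h2} and Cauchy--Schwarz, this part contributes $\la|E|/(qR)=T^{-1-\tau}|E|$. Hence $\mu\la\mu/L+T^{-1-\tau}$, which contradicts \eqref{hyp}.
\end{proof}

\section{The incidence approach in high dimensions}\label{s5}

When $n$ is much larger than $k$, we can estimate $\Phi_\ell$ directly. Open the Kloosterman sums and sum over $x$ first. We meet $\E_xe(\sum_js_j|x-y_j|^2/\ell)$ with all $s_j\ne0$. This has modulus $\ell^{-n/2}$ if $\sum s_j\neq0$. If $\sum s_j=0$, it vanishes unless $\sum s_jy_j=0$. Hence
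\begin{equation}\label{gauss}
|\Phi_\ell(\y)|\le\ell^{\frac{k-n}2}+\ell^{-\frac k2}\,\#\Big\{s\in\FF_\ell^k\setminus\{0\}:\sum s_j=0,\ \sum s_jy_j=0\Big\}.
\end{equation}
So we have to count affinely dependent tuples. The count below is modeled on the pigeonholing of Solymosi and Vu \cite{SV} for homogeneous sets, with residue classes in place of cubes.

\begin{theorem}\label{high}
For all sufficiently large $n$, \eqref{sub} holds with $p=2+\frac4{n-1-a}$ and $a=1-100n^{-1/2}$.
\end{theorem}
\begin{proof}
Let $k$ now be an even integer with $|k-\sqrt n|\le1$. With the notation of Section \ref{ext}, put $U=|E|^{-2/n}$ and $\delta=50n^{-1/2}$. Then \eqref{goal} follows from $\mu\la U^{-1+\delta/n}$. Fix $\eta>0$ and assume for contradiction that $\mu\ge N^\eta U^{-1+\delta/n}$.

\smallskip
\emph{Step 1: choice of a modulus.} Take random primes
$$d\sim U^{6k/n},\qquad r\sim U^{10k/n},\qquad\ell\sim U^{1-(16k+\delta)/n},$$
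and let $q=\ell dr\sim U^{1-\delta/n}$. We have $U^{-1}\le\mu\la U^{-n/(n+1)}$. Apply Proposition \ref{spread}(a) to $d,r,dr$ with $\nu=U$. Apply part (b) to $\ell,\ell d,\ell r$ with $\Theta=U$, and to $q$ with $\Theta=U^{1/\sqrt n}$. Each time $\theta$ is at most a negative power of $U$. So we can fix the primes and a set $E_*\subset E$ with $|E_*|\ge|E|/2$ such that:
\begin{enumerate}
\item for $t\in\{d,r,dr\}$, each $t$-coset contains at most $U$ points of $E_*$;
\item for $t\in\{\ell,\ell d,\ell r\}$, we have $A_t1_{E_*}\le U|E|$;
\item each $q$-coset contains at most $M=U^{1/\sqrt n}q^n|E|$ points of $E_*$.
\end{enumerate}

Let $g=f1_{E_*}$. By \eqref{low} and \eqref{mob},
$$\mu|E|\lesssim\|\Pi_qg\|_2^2=q^{-1}\sum_{t|q}\langle\cR_tg,g\rangle.$$
Each term with $t<q$ is $O(|E|)$, by \eqref{ker}. Indeed $t^{-\frac{n-1}2}U\le1$ in case (1), and $t^{\frac{n+1}2}U|E|\lesssim U^{3/2-3k}$ in case (2). So we reach a contradiction once we prove
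\begin{equation}\label{top}
|\langle\cR_qg,g\rangle|\lesssim|E|.
\end{equation}

\smallskip
\emph{Step 2: dependent tuples.} Put $\nu_0=(\ell d)^n|E|\sim U^{n/2-10k-\delta}$. Let $Y$ be the intersection of $E_*$ with an $\ell d$-coset, and assume that $m=|Y|\ge\nu_0/U$. In particular $m\ge U^{4k}$. We claim that
\begin{equation}\label{dep}
\E_{\y\in Y^k}|\Phi_\ell(\y)\Phi_d(\y)|\lesssim\ell^{\frac{k-n}2}+\frac{\ell^{1-k/2}d^k}m.
\end{equation}

By (1) and (2), a class mod $\ell$ contains at most $U$ points of $Y$, and a class mod $d$ contains at most $U^2d^{-n}m$. So the affine span mod $\ell$ of at most $k-1$ points contains at most $U^k$ points of $Y$. Their affine span mod $d$ contains at most $U^{-5k}m$.

Tuples that are affinely independent mod $\ell$ contribute $O(\ell^{(k-n)/2})$, by \eqref{gauss}. Tuples with two independent affine relations mod $\ell$ have probability $O(U^{2k}/m^2)=O(U^{-2k}/m)$, which is acceptable.

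For the remaining tuples we may assume that $y_1,\dots,y_{k-1}$ are independent mod $\ell$ and that $y_k$ lies in their span. This has probability at most $U^k/m$, and $|\Phi_\ell|\lesssim\ell^{1-k/2}$. There are three cases.

If $y_1,\dots,y_k$ are independent mod $d$, then $|\Phi_d|\le d^{(k-n)/2}\le U^{-2k}$, and the contribution is acceptable. If $y_1,\dots,y_{k-1}$ are dependent mod $d$, the probability drops to $O(U^{-4k}/m)$, which is again acceptable.

In the last case $y_k$ lies in the span of $y_1,\dots,y_{k-1}$ both mod $\ell$ and mod $d$. Let $\mathcal N$ be the number of points of $Y$ in both spans. They occupy at most $d^k$ classes mod $d$. So $\mathcal N\le d^k+\mathcal N'$, where $\mathcal N'$ counts the pairs $y\neq y'$ among them that are congruent mod $d$. Such $y,y'$ are distinct mod $\ell$. Hence $y,y'$ and some $k-3$ of the $y_j$ have the same span mod $\ell$ as $y_1,\dots,y_{k-1}$. Choosing these points first, and the other two $y_j$ last, we get
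$$\sum_{y_1,\dots,y_{k-1}}\mathcal N'\lesssim m\cdot U^2d^{-n}m\cdot m^{k-3}\cdot U^{2k}\le m^{k-1}.$$
So the last case has probability $O(d^k/m)$. This proves \eqref{dep}.

\smallskip
\emph{Step 3: the bilinear form.} Let $X$ be the intersection of $E_*$ with a $q$-coset. Split it into sets $Y$ according to the class mod $r$. The sets with $|Y|<\nu_0/U$ contain at most $M/U$ points in all.

For any other $Y$, the factor $\kappa_r(x-y)$ does not depend on $y\in Y$. By (1), the projection from $X$ to $\FF_\ell^n\times\FF_d^n$ is at most $U$-to-one. H\"older's inequality, (3) and \eqref{kar} give
$$\sum_{x\in X}\Big|\sum_{y\in Y}g(y)\kappa_q(x-y)\Big|\lesssim|Y|\,M\Big(\frac{U(\ell d)^n}M\,\E_{\y\in Y^k}|\Phi_\ell\Phi_d|\Big)^{1/k}.$$
We have $(\ell d)^n/M\lesssim U^{n/2-10k}$. So by \eqref{dep} the expression in parentheses is $O(U^{-k}+U^4\ell^{-k/2}d^k)$, and its $k$th root is $O(U^{-1/2+20/\sqrt n})$. Sum over $Y$, integrate over the cosets and use \eqref{ker}. This yields
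$$|\langle\cR_qg,g\rangle|\lesssim q^{-\frac{n-1}2}\,U^{-\frac12+\frac{20}{\sqrt n}}M|E|\lesssim U^{\frac{21}{\sqrt n}-\frac\delta2}|E|,$$
which implies \eqref{top}.
\end{proof}

\section{Level set estimates using the circle method}\label{s6}

The level set estimate used in \cite{BD2,BD3} is tied to the exponent $\frac{2(n-1)}{n-3}$ throughout its range. So (i) alone does not give (ii). We sharpen that estimate by keeping track of the overlaps between major arcs.

\begin{proposition}\label{circ}
Let $\epsilon>0$, let $N^{1+\epsilon}\le T\le N^2$, and let $F$ be an eigenfunction with $\|F\|_2=1$. If
$$\alpha^2\ge N^\epsilon\big(T^{\frac{n-2}2}+N^{\frac32}T^{\frac{n-4}2}\big),$$
then $\alpha^2|\{|F|>\alpha\}|\la T^{-1}$.
\end{proposition}

Let $K$ be the convolution kernel of $P$. We use Magyar's refinement \cite{Ma} of the formula from \cite{MSW}; see \cite{ZZ} for another application to eigenfunctions. For $n\ge4$ it states that
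$$K(x)=c_n\lambda^{\frac n2-1}\sum_{q\le\sqrt\lambda}\sum_{m\in\Z^n}\K(q,m)\,\psi(qx-m)\,\widehat\sigma\Big(\sqrt\lambda\big(x-\frac mq\big)\Big)+O_\epsilon(N^{\frac{n-1}2+\epsilon}).$$
Here $\sigma$ is the surface measure on the unit sphere, and $\psi$ is a smooth cutoff supported in $[-\frac14,\frac14]^n$ and equal to $1$ on $[-\frac18,\frac18]^n$. The coefficients are
$$\K(q,m)=q^{-n}\sum_{\xi\bmod q}c_q(\Delta_\xi)\,e(\xi\cdot m/q).$$
Weil's bound gives $|\K(q,m)|\lesssim_\epsilon q^{-\frac{n-1}2+\epsilon}\gamma(q)^{1/2}$, where $\gamma(2^vq')=2^v\gcd(q',\lambda)$ for odd $q'$. Note that $\sum_{q\le H}\gamma(q)\la H\log2H$.

\begin{proof}[Proof of Proposition \ref{circ}]
Let $M=N^2/T$. Call a pair $(q,m)$ \emph{primitive} if each prime factor of $q$ divides the denominator of the rational point $m/q$. Every pair is uniquely of the form $(qq',q'm)$ with $(q,m)$ primitive and $\gcd(q,q')=1$. Moreover $\K(qq',q'm)=\K(q,m)\K(q',0)$. Define
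$$K^0(x)=c_n\lambda^{\frac n2-1}\sum_{\substack{(q,m)\text{ primitive}\\q\le M}}\mathfrak S_q\,\K(q,m)\,\psi\Big(\frac NM(qx-m)\Big)\,\widehat\sigma\Big(\sqrt\lambda\big(x-\frac mq\big)\Big),$$
where $\mathfrak S_q=\sum_{\gcd(q',q)=1}\K(q',0)$. This series converges absolutely and $|\mathfrak S_q|\la1$.

We first estimate $K-K^0$. Put $h=q+N|qx-m|_\infty$. In both sums, the term indexed by $(q,m,q')$ vanishes unless $q\le N$ and $|qx-m|_\infty\le\frac14$. Its size is
$$\lesssim_\epsilon N^{n-2}(qq')^\epsilon\,\gamma(qq')^{1/2}(q'h)^{-\frac{n-1}2}.$$
The two terms agree if $h\le M/8$ and $q'h\le N/8$. The terms with $q'h>N/8$ have $q'h\gtrsim\max(qq',N)$, so their total is $\la N^{(n-1)/2}$.

For the terms with $h>M/8$ we sum over $q'$ first, and then over dyadic ranges $h\sim H$. We claim that the number of relevant primitive pairs with $h\le H$ is $\la1+H^2/N$. If all these pairs give the same point $m/q$, then all the $q$ have the same prime factors, and there are $\la1$ of them. Otherwise, for some $i$, the points $(q,m_i)$ are not all proportional. They lie in a symmetric parallelogram of area $O(H^2/N)$, which therefore contains $O(H^2/N)$ lattice points. As $q$ determines $m$, the claim follows.

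By Cauchy--Schwarz, the range $h\sim H$ contributes $\la N^{n-2}H^{-\frac{n-2}2}(1+HN^{-1/2})$. This is nonincreasing in $H$ because $n\ge4$. Hence
\begin{equation}\label{sup}
\|K-K^0\|_\infty\la T^{\frac{n-2}2}+N^{\frac32}T^{\frac{n-4}2}.
\end{equation}

Next, the Fourier coefficient $\widehat{K^0}(\xi)$ equals
$$c_n\lambda^{\frac n2-1}\sum_{q\le M}\mathfrak S_q\prod_{\ell^v\|q}\big(c_{\ell^v}(\Delta_\xi)-\K(\ell^v,0)\big)\int\psi\Big(\frac{Nqz}M\Big)\widehat\sigma(\sqrt\lambda z)e(-\xi\cdot z)\,dz.$$
The product is $\la\gcd(q,\Delta_\xi)$. The integral is the normalized measure on the sphere of radius $\sqrt\lambda$, smoothed at scale $Nq/M$. So it is $O(\frac MqN^{-n}(1+|\xi|/N)^{-1})$. The divisor bound now gives
\begin{equation}\label{mult}
|\widehat{K^0}(\xi)|\la\frac M{N^2}=\frac1T\ \text{ if }\xi\notin\F_{n,\lambda},\qquad|\widehat{K^0}(\xi)|\la\frac{M^2}{N^2}\le N^{-2\epsilon}\ \text{ if }\xi\in\F_{n,\lambda}.
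\end{equation}

We finish with the Stein--Tomas argument, as in \cite{Bo}. Let $E=\{|F|>\alpha\}$ and $f=1_EF/|F|$, so that $\alpha^2|E|^2\le\|Pf\|_2^2=\langle K*f,f\rangle$. By \eqref{sup} and \eqref{mult}, for large $N$ and each $\epsilon'>0$,
$$\|Pf\|_2^2\le\tfrac14\|Pf\|_2^2+\tfrac14\alpha^2|E|^2+O_{\epsilon'}(N^{\epsilon'}T^{-1}|E|).$$
The result follows.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s7}

Part (i) follows from Theorems \ref{all} and \ref{high} and H\"older's inequality, once $C$ is large enough.

For (ii), recall that $|\F_{n,\lambda}|\la N^{n-2}$, so that $\|F\|_\infty\la N^{\frac{n-2}2}\|F\|_2$. It is therefore enough to treat $p=2+\frac4{n-3+b}$. Let $\|F\|_2=1$ and $1\le\alpha\le\|F\|_\infty$. Define $T$ by
$$\alpha^2=N^{1-b}\,T^{\frac{n-3+b}2},$$
and note that $T\la N^2$. We claim that
\begin{equation}\label{fin}
\alpha^2|\{|F|>\alpha\}|\la T^{-1}.
\end{equation}

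Put $T_0=N^{3/(3-a)}$. By the choice of $b$,
$$\frac{\alpha^2}{T^{\frac{n-1-a}2}}=\Big(\frac{T_0}T\Big)^{\frac{2-a-b}2},\qquad\frac{\alpha^2}{N^{\frac32}T^{\frac{n-4}2}}=\Big(\frac T{T_0}\Big)^{\frac{1+b}2},\qquad\frac{\alpha^2}{T^{\frac{n-2}2}}=\Big(\frac{N^2}T\Big)^{\frac{1-b}2}.$$
Fix a small $\epsilon>0$. If $T\le N^\epsilon T_0$, then part (i) and the first identity give
$$\alpha^2|\{|F|>\alpha\}|\la\alpha^{-\frac4{n-1-a}}\le N^{O(\epsilon)}T^{-1}.$$
If $T>N^\epsilon T_0$, the other two identities allow us to apply Proposition \ref{circ} with $N^{-\epsilon}T$ and $\epsilon/3$ in place of $T$ and $\epsilon$. This proves \eqref{fin}.

It follows that
$$\alpha^p|\{|F|>\alpha\}|\la\alpha^{p-2}T^{-1}=N^{\frac{2(1-b)}{n-3+b}}=N^{\frac{n-2}2p-n}.$$
Sum over dyadic $\alpha$. The set $\{|F|\le1\}$ contributes at most $1$, and we obtain \eqref{super}.\qed

\section{Possible further improvements}\label{s8}

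The argument of Section \ref{s7} turns any subcritical gain $a$ into the supercritical gain $a/(3-2a)$, which tends to $1$ with $a$. The obstacle to the full conjecture is therefore in the bilinear form. It would take a saving of about $q^{1/2}$ over the trivial bound, for sets of about $q^{n/2}$ points in $(\Z/q\Z)^n$. Section \ref{s5} misses this by a factor $q^{O(1/k+k/n)}$, and we do not see how to remove both losses at once.

We did not optimize the constants in Sections \ref{s3} and \ref{s4}. The gain there is small mainly because $k$ is large. An explicit description of the set $Z$ in Lemma \ref{strat} might permit a much smaller $k$ when $n=4$ or $n=5$.

The case $n=3$ is not covered. If $W$ is the null cone in $\A^3$ and $x\in W$, then $|x-y|^2$ is a constant times the square of a bilinear form in the natural parameters of the cone. The Sali\'e sums become sums of additive characters, and Lemma \ref{weak} fails. A separate treatment of this configuration would be needed to go beyond $L^4(\T^3)$ by our method.

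\end{document}
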